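# Dörfler marking is instance optimal without coarsening

Claude

*Autonomous unpublished manuscript*

**Abstract.** Canuto, Nochetto and Verani proved that the adaptive Fourier–Galerkin method ADFOUR attains optimal algebraic rates if its marking parameter θ is small. For exponential rates they had to add coarsening. We prove that ADFOUR itself is instance optimal: for every solution it matches best N-term approximation up to constants. This holds for all θ < 1 if the coefficients are continuous, or piecewise continuous on polytopes. For bounded measurable coefficients of contrast κ it holds for θ < 2√κ/(1+κ), and this threshold is sharp. A preconditioned variant, also without coarsening, has cardinality constant arbitrarily close to 1. The same counting argument gives instance optimality of the standard adaptive finite element method.

## 1. Setting and known results

Let $A$ be a self-adjoint operator on $\ell^2$ over a countable index set, with $0<\alpha\le A\le\beta$. Put $\kappa=\beta/\alpha$ and $\|v\|_A^2=\langle Av,v\rangle$. We solve $Au=f$.

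The main example is the problem of [CNV],
$$-\nabla\cdot(\nu\nabla u)+\sigma u=f\quad\text{on }(\mathbb R/2\pi\mathbb Z)^d,\qquad \alpha\le\nu,\sigma\le\beta ,$$
written in the $H^1$-normalized Fourier basis. Let $\mathsf T_g$ be convolution on $\ell^2(\mathbb Z^d)$ with the Fourier coefficients $\hat g_k=(2\pi)^{-d}\int g e^{-ik\cdot x}dx$, so that $\|\mathsf T_g\|\le\|g\|_\infty$. With $c_k=(1+|k|^2)^{1/2}$,
$$A=\sum_{i=1}^dD_i\mathsf T_\nu D_i+D_0\mathsf T_\sigma D_0,\qquad D_i=\operatorname{diag}(k_i/c_k),\quad D_0=\operatorname{diag}(1/c_k).\tag{1}$$

Let $P_\Lambda$ be the coordinate projection onto $\Lambda$, and let $Q_\Lambda=I-P_\Lambda$. Define
$$E_N(v)=\min_{|S|\le N}\|Q_Sv\|,\qquad \mathcal N(v,\varepsilon)=\min\{|S|:\|Q_Sv\|\le\varepsilon\},$$
$$m(r,\theta)=\min\{|M|:\|P_Mr\|\ge\theta\|r\|\}.$$
For finite $\Lambda$, the Galerkin solution $u_\Lambda$ is the $A$-orthogonal projection of $u$ onto the range of $P_\Lambda$.

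**The algorithm.** Fix $0\le\gamma<\theta<1$ and $B\ge1$, and start from $\Lambda_0=\emptyset$. At step $n$, let $u_n=u_{\Lambda_n}$ and $r_n=f-Au_n$. Choose $\tilde r_n$ and $M_n$ with
$$\|r_n-\tilde r_n\|\le\gamma\|\tilde r_n\|,\qquad \|P_{M_n}\tilde r_n\|\ge\theta\|\tilde r_n\|,\qquad |M_n|\le B\,m(\tilde r_n,\theta),\tag{2}$$
and set $\Lambda_{n+1}=\Lambda_n\cup M_n$. Write $e_n=\|u-u_n\|$. We let the loop run forever; it becomes stationary if $e_n=0$.

The case $\gamma=0$, $B=1$ is ADFOUR. The scheme also contains the feasible variant F-ADFOUR ($\gamma>0$) and the aggressive variant A-ADFOUR ($B$ is the number of lattice points in the enrichment ball) of [CNV].

**Known results.** The usual benchmarks are the classes
$$E_N(u)\le U(N+1)^{-s}\quad\text{(algebraic)},\qquad E_N(u)\le Ue^{-\eta N^\tau},\ \ 0<\tau\le1\quad\text{(exponential)}.$$

- In [CNV, §7], following [GHS, S], ADFOUR attains the algebraic rates for $\theta<\kappa^{-1/2}$. Larger θ is treated for A-ADFOUR under decay assumptions on $A$.
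- In the exponential class that argument gives only $|\Lambda_n|\lesssim|\log e_n|^{1+1/\tau}$, instead of $|\log e_n|^{1/\tau}$. The residual can be less sparse than the solution, and [CNV, §8] adds coarsening. The coarsened sets are optimal, but the bounds for the intermediate Galerkin spaces lose in η or in τ.
- Canuto, Nochetto, Stevenson and Verani [CNSV] avoid coarsening by letting $\theta_n\to1$. They obtain quadratic convergence, with an exponent that is in general smaller than τ. They describe proving the optimal growth of $|\Lambda_n|$ for a practical linearly convergent algorithm as "very hard if not impossible".
- For finite elements and the Poisson problem, Diening and Storn [DS] recently proved optimal *algebraic rates* for all θ < 1. An abstract example [DK] shows that this does not follow from the usual axioms of adaptivity.
- *Instance optimality* is known for other algorithms: with coarsening [BDD], for a modified maximum strategy in two dimensions [DKS], and for orthogonal matching pursuit, which adds one index per step [Z, CDD].

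## 2. New results

Call the algorithm **instance optimal** if there are $C,c>0$ such that
$$|\Lambda_{n+1}|\le C\,\mathcal N(u,c\,e_n)\qquad\text{for all }u\in\ell^2\text{ and all }n\text{ with }e_n>0.\tag{3}$$
This implies
$$e_n\le c^{-1}E_N(u)\qquad\text{whenever }|\Lambda_n|>CN .$$
Taking $N=\lceil|\Lambda_n|/C\rceil-1$ gives, in the two classes respectively,
$$e_n\le c^{-1}C^sU\,|\Lambda_n|^{-s},\qquad e_n\le c^{-1}e^{\eta}U\exp\big(-\eta C^{-\tau}|\Lambda_n|^\tau\big).\tag{4}$$

**Definition.** A norm-bounded family $\mathcal F$ of operators on $\ell^2$ is *sparsity preserving* if for every $\varepsilon>0$ there is $K$ such that
$$\mathcal N(Tz,\varepsilon\|z\|)\le K|\operatorname{supp}z|$$
for all $T\in\mathcal F$ and all finitely supported $z$. We use the same term for a single operator.

Put
$$\theta_\kappa=\frac{2\sqrt\kappa}{1+\kappa}.$$
Let $\theta_A=1$ if $A$ is sparsity preserving, and $\theta_A=\theta_\kappa$ otherwise. Call a function *piecewise continuous on polytopes* if it is a finite sum $\sum g_i1_{G_i}$, where each $G_i\subset[-\pi,\pi]^d$ is a closed convex polytope and $g_i\in C(G_i)$. This includes all continuous functions.

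**Theorem 1.** *Algorithm (2) is instance optimal if $(\theta+\gamma)/(1-\gamma)<\theta_A$. The constants depend only on $A,\theta,\gamma,B$. In particular, for (1), ADFOUR is instance optimal*

- *for every $\theta\in(0,1)$, if ν and σ are piecewise continuous on polytopes;*
- *for every $\theta\in(0,\theta_\kappa)$, if ν and σ are merely measurable.*

By (4), the optimal exponents $s$ and τ are attained without coarsening and without smoothness of the coefficients.

The loss in η can be removed by marking a preconditioned residual. Put $\omega=2/(\alpha+\beta)$ and $q=(\kappa-1)/(\kappa+1)$.

**Algorithm P.** Take any $\rho_n\in(0,\frac12]$ and nonincreasing $\xi_n\in(0,\frac1{10}]$, and start from $\Lambda_0=\emptyset$. At step $n$, choose $p_n\ge1$ with $\sqrt\kappa\,q^{p_n}\le\xi_n\rho_n$ and form
$$w_n=Q_{\Lambda_n}\,\omega\sum_{i=0}^{p_n-1}(I-\omega A)^ir_n .$$
Build $M_n$ by taking entries of $w_n$ in order of decreasing modulus until $\|Q_{M_n}w_n\|\le\rho_n\|w_n\|$. Set $\Lambda_{n+1}=\Lambda_n\cup M_n$.

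**Theorem 2.** *For every $A$, Algorithm P satisfies $e_n\le\sqrt\kappa\,(3/4)^n\|u\|$ and $e_{n+1}\le\frac32\sqrt\kappa\,\rho_ne_n$. Moreover:*

*(a) For every $\zeta>0$ there is ξ, depending only on ζ, such that the choice $\xi_n\equiv\xi$ gives*
$$|\Lambda_n|\le(1+\zeta)\,\mathcal N\Big(u,\frac{2\xi}{3\sqrt\kappa}\,e_n\Big)\qquad\text{for all }u,n.$$

*(b) If $\xi_n=1/(n+10)$, and $u$ has infinite support and lies in the exponential class, then*
$$e_n\le\exp\big(-(\eta-o(1))|\Lambda_n|^\tau\big).$$

These bounds cover every Galerkin space the algorithm uses. The choice $\rho_n=\min\{\frac12,\|r_n\|/\|r_0\|\}$ gives quadratic convergence as in [CNSV], now with no loss in τ and asymptotically none in η.

The restrictions in Theorem 1 are necessary.

**Theorem 3.** *In (b)–(d), $A$ is given by (1) with $\sigma=1$.*

*(a) ADFOUR is instance optimal for all $\theta\in(0,1)$ if and only if $A$ is sparsity preserving.*

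*(b) Let $d=1$ and $\kappa>1$. There is a measurable ν with values in $\{1,\kappa\}$ for which ADFOUR is not instance optimal for any $\theta>\theta_\kappa$.*

*(c) Let $d=2$ and $\nu=1+1_{\mathbb D}$, where $\mathbb D$ is the unit disc. Then ADFOUR is not instance optimal for any θ sufficiently close to 1.*

*(d) Let $d=1$, $\nu=\frac12+(2+2\cos x)^2$ and $\eta>0$. There is $u$ with $E_N(u)\simeq e^{-\eta N}$ such that, for every θ, ADFOUR (marking the largest entries) has $e_n\ge c_\theta e^{-\frac23\eta|\Lambda_n|}$ with $c_\theta>0$.*

Theorem 4 in Section 8 is the finite element analogue of Theorem 1.

As in [CNV], all results concern cardinalities, not arithmetic cost. The endpoint $\theta=\theta_\kappa$ is not decided.

## 3. The counting lemma

Throughout, write
$$v_j=Q_{\Lambda_j}u,\qquad t_j=\|v_j\|.$$
The classical argument [GHS, S] charges each step to a whole optimal set $S$. We charge step $j$ only to those elements of $S$ that the algorithm activates in the next $L$ steps. A related observation, that a small error forces most relevant indices to be active, is used in [Z, CDD].

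**Lemma 1.** *Let $\Lambda_0\subset\Lambda_1\subset\cdots$ be any nested sets and let $L\ge1$. Suppose that $\varepsilon_j\ge\varepsilon>0$ and $t_{j+L}\le\varepsilon_j$ for $0\le j\le n$. Then*
$$\sum_{j=0}^n\mathcal N(v_j,2\varepsilon_j)\le L\,\mathcal N(u,\varepsilon).$$

*Proof.* Choose $S$ with $|S|=\mathcal N(u,\varepsilon)$ and $\|Q_Su\|\le\varepsilon$. Put $W_j=S\cap(\Lambda_{j+L}\setminus\Lambda_j)$. An index outside $\Lambda_j\cup W_j$ lies outside $S$ or outside $\Lambda_{j+L}$. Hence
$$\|Q_{W_j}v_j\|\le\varepsilon+t_{j+L}\le2\varepsilon_j,$$
so $\mathcal N(v_j,2\varepsilon_j)\le|W_j|$. Each index lies in at most $L$ of the sets $\Lambda_{j+L}\setminus\Lambda_j$. Therefore $\sum_j|W_j|\le L|S|$. ∎

## 4. Sparsity-preserving operators

Let $R_\Lambda$ be the linear map $u\mapsto A(u-u_\Lambda)$. Then $P_\Lambda R_\Lambda=0$ and $R_\Lambda=R_\Lambda Q_\Lambda$. We have $Q_\Lambda(u-u_\Lambda)=Q_\Lambda u$, and $\|u-u_\Lambda\|_A\le\|Q_\Lambda u\|_A$ by minimality. Together with $\alpha\|v\|_A^2\le\|Av\|^2\le\beta\|v\|_A^2$, this gives
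$$\|Q_\Lambda u\|\le\|u-u_\Lambda\|\le\alpha^{-1/2}\|u-u_\Lambda\|_A\le\sqrt\kappa\,\|Q_\Lambda u\|,\tag{5}$$
$$\alpha\|Q_\Lambda u\|\le\|R_\Lambda u\|\le\beta\|Q_\Lambda u\|.\tag{6}$$

**Lemma 2.**

*(i) Bounded families of diagonal operators are sparsity preserving. The property passes to sums and products of families, and to norm limits that are uniform over the family.*

*(ii) If $A$ is sparsity preserving, so is the family $\{R_\Lambda:\Lambda\text{ finite}\}$.*

*(iii) A bounded operator on $\ell^2$ that is also bounded on $\ell^p$ for some $1\le p<2$ is sparsity preserving.*

*(iv) If ν and σ are piecewise continuous on polytopes, the operator (1) is sparsity preserving.*

Our definition plays the role of "estimator concentration" in [DS], where an argument like (iii) is also used.

*Proof.* (i) Diagonal operators do not enlarge supports. Sums and uniform limits follow from the triangle inequality, because $\|v-w\|\le\varepsilon$ implies $\mathcal N(v,\varepsilon)\le|\operatorname{supp}w|$.

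For a product $TT'$, approximate $T'z$ by $y=P_MT'z$, and then $Ty$ by $P_{M'}Ty$. The error is at most $\varepsilon(\|T\|+\|T'\|)\|z\|$. The support has size at most $KK'|\operatorname{supp}z|$.

(ii) The operator $H_\Lambda=I-\omega P_\Lambda A$ fixes $z-z_\Lambda$. It maps the range of $P_\Lambda$ into itself, with norm at most $q$ there. Since $\|z_\Lambda\|\le\sqrt\kappa\|z\|$,
$$\|AH_\Lambda^kz-R_\Lambda z\|=\|AH_\Lambda^kz_\Lambda\|\le\beta\sqrt\kappa\,q^k\|z\|.$$
For fixed $k$, the family $\{AH_\Lambda^k\}_\Lambda$ is sparsity preserving by (i). Let $k\to\infty$ and use (i) again.

(iii) Let $s=|\operatorname{supp}z|$. The inequalities of Stechkin and Hölder give
$$E_{Ks}(Tz)\le(Ks)^{1/2-1/p}\|Tz\|_p\le K^{1/2-1/p}\|T\|_{p\to p}\|z\|.$$

(iv) After subdividing the polytopes, ν and σ are uniform limits (almost everywhere) of linear combinations of indicators of convex polytopes $G$. By (1), (i) and (iii), it suffices to show that $\mathsf T_{1_G}$ is bounded on $\ell^p$ for $1<p<\infty$. This is a standard transference argument, which we recall.

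For $y\in\mathbb R^d$, put $\Phi(y)=(2\pi)^{-d}\int_Ge^{-ix\cdot y}dx$. Convolution with Φ is a product of finitely many half-space Fourier projections. By M. Riesz's theorem it is bounded on $L^p(\mathbb R^d)$.

Let ψ be the same transform of a $C_c^\infty$ function equal to 1 on $G$. Then $\psi*\Phi*\psi=\Phi$, so $\mathsf T_{1_G}$ is the composition of the maps
$$v\mapsto\sum_kv_k\psi(\cdot-k),\qquad F\mapsto\Phi*F,\qquad F\mapsto(\psi*F)|_{\mathbb Z^d}.$$
Since ψ is a Schwartz function, the first map is bounded from $\ell^p$ to $L^p$ and the last from $L^p$ to $\ell^p$. ∎

By (i), norm limits of bounded matrices with boundedly many nonzero entries per column are also sparsity preserving. So Theorem 1 applies with $\theta_A=1$ to compressible wavelet matrices and to the exponentially decaying Legendre matrices of [CNSV].

## 5. Proof of Theorem 1

The sparsity class of the residual plays no role, because marking resolves the residual only to a fixed *relative* accuracy.

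**Lemma 3.** *For each $\vartheta\in(0,\theta_A)$ there are $K,\delta>0$ such that, for all $u$ and all finite Λ,*
$$m(R_\Lambda u,\vartheta)\le K\,\mathcal N\big(Q_\Lambda u,\delta\|Q_\Lambda u\|\big).$$

*Proof.* We first find $\vartheta'\in(\vartheta,1]$ and $K$, independent of Λ, such that
$$m(R_\Lambda z,\vartheta')\le K|\operatorname{supp}z|\qquad\text{for all finitely supported }z=Q_\Lambda z.\tag{7}$$

If $A$ is sparsity preserving, take any $\vartheta'\in(\vartheta,1)$. Apply Lemma 2(ii) with $\varepsilon=\alpha\sqrt{1-\vartheta'^2}$. By (6), $\varepsilon\|z\|\le\sqrt{1-\vartheta'^2}\,\|R_\Lambda z\|$, which proves (7).

Otherwise take $\vartheta'=\theta_\kappa$ and $K=1$. Put $y=z-z_\Lambda$. From $(A-\alpha)(\beta-A)\ge0$ we get the Kantorovich-type inequality
$$(\alpha+\beta)\langle Ay,y\rangle\ge\|Ay\|^2+\alpha\beta\|y\|^2\ge2\sqrt{\alpha\beta}\,\|Ay\|\,\|y\|.$$
Here $Ay=R_\Lambda z$, $\langle Ay,y\rangle=\langle R_\Lambda z,z\rangle$ and $\|y\|\ge\|z\|$. Cauchy–Schwarz now gives $\|P_{\operatorname{supp}z}R_\Lambda z\|\ge\theta_\kappa\|R_\Lambda z\|$, which proves (7).

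Now put $\delta=(\vartheta'-\vartheta)/(2\kappa)$, $v=Q_\Lambda u$ and $r=R_\Lambda u$. Let $z$ be a restriction of $v$ to $\mathcal N(v,\delta\|v\|)$ indices with $\|v-z\|\le\delta\|v\|$. By (6), $\|r-R_\Lambda z\|\le\kappa\delta\|r\|$. The set $M$ supplied by (7) therefore satisfies
$$\|P_Mr\|\ge\vartheta'(1-\kappa\delta)\|r\|-\kappa\delta\|r\|\ge\vartheta\|r\|.\qquad∎$$

*Proof of Theorem 1.* Put
$$\theta_-=\frac{\theta-\gamma}{1+\gamma}>0,\qquad\theta_+=\frac{\theta+\gamma}{1-\gamma}<\theta_A.$$

*Contraction* (as in [CNV]). By (2), $\|P_{M_j}r_j\|\ge\theta_-\|r_j\|$. Since $P_{M_j}r_{j+1}=0$,
$$\beta\|u_{j+1}-u_j\|_A^2\ge\|r_j-r_{j+1}\|^2\ge\theta_-^2\|r_j\|^2\ge\alpha\theta_-^2\|u-u_j\|_A^2 .$$
By Pythagoras, the energy error contracts by the factor $\rho=(1-\theta_-^2/\kappa)^{1/2}$. Then (5) gives
$$t_{j+L}\le\sqrt\kappa\,\rho^Lt_j.\tag{8}$$

*One step.* If $\|P_Mr_j\|\ge\theta_+\|r_j\|$, then
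$$\|P_M\tilde r_j\|\ge\big(\theta_+(1-\gamma)-\gamma\big)\|\tilde r_j\|=\theta\|\tilde r_j\|.$$
Hence Lemma 3 with $\vartheta=\theta_+$ gives
$$|M_j|\le B\,m(r_j,\theta_+)\le BK\,\mathcal N(v_j,\delta t_j).$$

*Summation.* Fix $L$ with $\sqrt\kappa\,\rho^L\le\delta/2$. Apply Lemma 1 with $\varepsilon_j=\delta t_j/2$ and $\varepsilon=\varepsilon_n$, and then use (5):
$$|\Lambda_{n+1}|\le\sum_{j=0}^n|M_j|\le BKL\,\mathcal N\Big(u,\frac{\delta t_n}2\Big)\le BKL\,\mathcal N\Big(u,\frac{\delta e_n}{2\sqrt\kappa}\Big).$$
This is (3). The statements about (1) follow from Lemma 2(iv) and $\theta_A\ge\theta_\kappa$. ∎

## 6. Proof of Theorem 2

Put $a_j=\rho_jt_j$. Summing the geometric series in the definition of $w_j$ gives
$$w_j-v_j=-Q_{\Lambda_j}(I-\omega A)^{p_j}(u-u_j).$$
By (5) and the choice of $p_j$,
$$\|w_j-v_j\|\le\xi_ja_j.\tag{9}$$
Only (9) is used below, so $w_j$ may be evaluated inexactly as long as (9) holds. It implies
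$$t_{j+1}=\|Q_{M_j}v_j\|\le\rho_j(t_j+\xi_ja_j)+\xi_ja_j\le\tfrac32a_j\le\tfrac34t_j.\tag{10}$$
With (5), this proves both convergence estimates. It also shows that $a_j$ is nonincreasing and that $a_n\ge2e_{n+1}/(3\sqrt\kappa)$.

**Claim.** If $t_j>0$ and $\|Q_Su\|\le\xi_ja_j$, then
$$|M_j\setminus S|\le8\xi_j^2\,\mathcal N(v_j,2\xi_ja_j).\tag{11}$$

Let $\mu>0$ be the modulus of the last entry of $w_j$ put into $M_j$. By (9),
$$|M_j\setminus S|\,\mu^2\le\|Q_Sw_j\|^2\le4\xi_j^2a_j^2 .$$
Let $W$ be a set realizing $\mathcal N(v_j,2\xi_ja_j)$, so that $\|Q_Ww_j\|\le3\xi_ja_j$. Let $M'$ be $M_j$ without its last index. The stopping rule fails for $M'$, and all entries of $w_j$ outside $M'$ have modulus at most μ. Hence
$$(1-\xi_j)^2a_j^2\le\rho_j^2\|w_j\|^2<\|Q_{M'}w_j\|^2\le|W|\mu^2+9\xi_j^2a_j^2 .$$
Since $\xi_j\le\frac1{10}$, this gives $|W|\mu^2\ge a_j^2/2$. The claim follows.

It suffices to bound $|\Lambda_{n+1}|$ when $t_n>0$. Put $N_j=\mathcal N(u,\xi_ja_j)$, and let $S$ realize $N_n$. Then (11) applies for all $j\le n$, so
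$$|\Lambda_{n+1}|\le N_n+8\sum_{j=0}^n\xi_j^2\,\mathcal N(v_j,2\xi_ja_j).\tag{12}$$

(a) Let $L=\lceil\log(2/\xi)/\log(4/3)\rceil$. By (10), $t_{j+L}\le2(3/4)^La_j\le\xi a_j$. Lemma 1 and (12) give
$$|\Lambda_{n+1}|\le(1+8\xi^2L)\,\mathcal N(u,\xi a_n).$$
Choose ξ so small that $8\xi^2L\le\zeta$, and use the lower bound for $a_n$.

(b) We have $\mathcal N(v_j,2\xi_ja_j)\le N_j$. The $N_j$ are nondecreasing and tend to infinity, and $\sum\xi_j^2<\infty$. By dominated convergence, (12) gives $|\Lambda_{n+1}|\le(1+o(1))N_n$. Also
$$N_n\le1+\Big(\frac1\eta\log\frac{3\sqrt\kappa\,U}{2\xi_ne_{n+1}}\Big)^{1/\tau}.$$
Since $e_n$ decays at least geometrically, $\log(1/\xi_n)=o(\log(1/e_{n+1}))$. Thus $\eta|\Lambda_{n+1}|^\tau\le(1+o(1))\log(1/e_{n+1})$. ∎

## 7. Proof of Theorem 3

Let $V_h$ be translation by $(h,0,\dots,0)$ on $\ell^2(\mathbb Z^d)$. It commutes with every $\mathsf T_g$. As $h\to+\infty$, $V_h^{-1}D_iV_h$ tends strongly to $I$ for $i=1$, and to $0$ for $i\ne1$. So (1) gives
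$$V_h^{-1}AV_h\to\mathsf T_\nu\quad\text{strongly}.\tag{13}$$

### (a) The characterization

Sufficiency is Theorem 1. Conversely, apply (3) with $n=0$ to a finitely supported $u=z$:
$$\mathcal N\big(Az,\beta\sqrt{1-\theta^2}\,\|z\|\big)\le m(Az,\theta)=|\Lambda_1|\le C|\operatorname{supp}z|.$$
Thus $A$ is sparsity preserving as soon as ADFOUR is instance optimal along some sequence $\theta\to1$.

### (b) The threshold

Let $g$ be 1-periodic, equal to κ on $[0,1/(1+\kappa))$ and to 1 on the rest of $[0,1)$. Its mean is $\bar g=2\kappa/(1+\kappa)$. Its Fourier coefficients are $O(1/|\ell|)$, and its Fourier series converges boundedly to $g$ off a countable set.

For any interval $J$, any $\lambda>0$ and any $\ell\ne0$, van der Corput's lemma [St, Ch. VIII, §1] gives
$$\Big|\int_Je^{i(2\pi\ell\lambda x^2-kx)}dx\Big|\le C(|\ell|\lambda)^{-1/2}.$$
Summing over ℓ yields
$$\sup_k\Big|\int_J\big(g(\lambda x^2)-\bar g\big)e^{-ikx}dx\Big|\le C_\kappa\lambda^{-1/2}.\tag{14}$$

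Use the measure $dx/2\pi$ on the circle. For $j\ge1$, let $\varphi_j$ be the $L^2$-normalized indicator of $J_j=(2^{-j},2^{1-j})$. Choose a finitely supported $z_j$ with $\|z_j-\hat\varphi_j\|\le1/j$, and put $s_j=\max\{j,|\operatorname{supp}z_j|\}$.

Define $\nu(x)=g(\lambda_jx^2)$ on $J_j$, and $\nu=1$ elsewhere. By (14), we can take $\lambda_j$ so large that

- all Fourier coefficients of $(\nu-\bar g)\varphi_j$ have modulus at most $2^{-s_j/2}/j$;
- $\big|\int(\nu-\bar g)\varphi_j^2\big|\le1/j$.

The first property gives $\|P_M\mathsf T_\nu\hat\varphi_j\|\le\bar g+1/j$ whenever $|M|\le2^{s_j}$. Since $\nu^2=(1+\kappa)\nu-\kappa$, the second gives $\|\mathsf T_\nu\hat\varphi_j\|^2\to\kappa$.

By (13), choose $h_j$ with $\|V_{h_j}^{-1}AV_{h_j}z_j-\mathsf T_\nu z_j\|\le1/j$, and put $u^{(j)}=V_{h_j}z_j$. Then
$$\limsup_{j\to\infty}\ \max_{|M|\le2^{s_j}}\frac{\|P_MAu^{(j)}\|}{\|Au^{(j)}\|}\le\frac{\bar g}{\sqrt\kappa}=\theta_\kappa .$$
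So for $\theta>\theta_\kappa$ and large $j$, the first step activates more than $2^{s_j}$ modes, although $u^{(j)}$ has at most $s_j$ modes. This contradicts (3).

### (c) The disc

Suppose the assertion is false. By the proof of (a), $A$ is sparsity preserving. By (13), so is $\mathsf T_\nu$, and hence so is $\mathsf T=\mathsf T_{1_{\mathbb D}}$. Let $K$ be the constant of $\mathsf T$ for $\varepsilon=1/100$. We obtain a contradiction by adapting Fefferman's disc multiplier argument [F].

We use Besicovitch's construction [St, Ch. X, §1]. For every $\delta>0$ there are finitely many open rectangles $X_j$, with long sides of length 1 in unit directions $b_j$, such that
$$\sum_j|X_j|=1,\qquad\Big|\bigcup_jX_j\Big|<\delta,$$
and the translates $X_j'=X_j+2b_j$ are pairwise disjoint. For large λ and $k\in\mathbb Z^2$, put
$$z_j(k)=\lambda^{-1}e^{-ik\cdot b_j}1_{X_j}(k/\lambda),\qquad z_j'(k)=\lambda^{-1}e^{-ik\cdot b_j}1_{X_j'}(k/\lambda).$$
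Both squared norms tend to $|X_j|$ as $\lambda\to\infty$.

Fix $j$ and define
$$F_\lambda(y)=\lambda^{-2}\sum_{k/\lambda\in X_j}e^{iy\cdot k/\lambda}\quad\text{on }[-\pi\lambda,\pi\lambda]^2,$$
extended by zero. These Riemann sums converge pointwise to $F(y)=\int_{X_j}e^{iy\cdot x}dx$. By Parseval their $L^2$ norms converge to that of $F$, so $F_\lambda\to F$ in $L^2$. Define $F_\lambda'$ and $F'$ in the same way from $X_j'$.

Parseval and the substitution $x=b_j+y/\lambda$ give
$$\langle\mathsf Tz_j,z_j'\rangle=\frac1{4\pi^2}\int_{|b_j+y/\lambda|<1}F_\lambda\overline{F_\lambda'}\,dy\ \longrightarrow\ \frac1{4\pi^2}\int_{y\cdot b_j<0}F\overline{F'}\,dy .$$
The half-plane Fourier projection is $\frac12(I\pm iH)$, where $H$ is the Hilbert transform in the direction $b_j$. So the limit has modulus
$$\frac{|X_j|}{2\pi}\int_2^3\!\!\int_0^1\frac{ds\,dt}{t-s}\ge\frac{|X_j|}{6\pi}>\frac{|X_j|}{20}.$$

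Take λ large, and multiply each $z_j'$ by a unimodular constant so that $\langle\mathsf Tz_j,z_j'\rangle\ge|X_j|/20$. With independent random signs $\chi_j$, put $z=\sum\chi_jz_j$ and $z'=\sum\chi_jz_j'$. For λ large enough,
$$\mathbb E\langle\mathsf Tz,z'\rangle\ge\tfrac1{20},\quad\mathbb E\|z\|^2\le2,\quad\|z'\|^2\le2,\quad\|z'\|_\infty\le\lambda^{-1},\quad|\operatorname{supp}z|\le\delta\lambda^2 .$$
For each choice of signs there is a set $M$ with $|M|\le K\delta\lambda^2$ and $\|Q_M\mathsf Tz\|\le\|z\|/100$. Since $\|\mathsf T\|\le1$,
$$|\langle\mathsf Tz,z'\rangle|\le\|z\|\,\|P_Mz'\|+\tfrac1{100}\|z\|\,\|z'\|\le\Big(\sqrt{K\delta}+\tfrac{\sqrt2}{100}\Big)\|z\|.$$
Taking expectations gives $\frac1{20}\le\sqrt{2K\delta}+\frac1{50}$. This is false for small δ.

### (d) The loss in η

The nonzero Fourier coefficients of ν are $(1,4,\frac{13}2,4,1)$. In particular, $A_{k\ell}=0$ for $|k-\ell|>2$. Put
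$$k_j=10^j,\qquad y_j=1_{\{k_j-1,\,k_j+1\}},\qquad u=\sum_{j\ge1}e^{-2\eta j}y_j .$$
Then $E_N(u)\simeq e^{-\eta N}$. By (13), the entries of $Ay_j$ on $Y_j=\{k_j-3,\dots,k_j+3\}$ tend to
$$\big(1,\ 4,\ \tfrac{15}2,\ 8,\ \tfrac{15}2,\ 4,\ 1\big).$$
So for large $j$ the strictly largest entry is at $k_j$, where $u$ vanishes.

Let $n_j$ be the first $n$ with $M_n\cap Y_j\ne\emptyset$; it exists because $t_n\to0$. Since $t_{n_j}\ge e^{-2\eta j}$, (8) gives $n_j=O(j)$.

We have $M_n\subset\operatorname{supp}r_n$. By induction, for $n\le n_j$ every index of $\Lambda_n$ lies within distance $2n+1$ of some $k_i$ with $i\ne j$. For large $j$, all these $k_i$ satisfy $|k_i-k_j|>2n_j+6$. Hence $r_{n_j}=e^{-2\eta j}Ay_j$ on $Y_j$, and therefore $k_j\in M_{n_j}$.

Thus there is $j_0$ such that, for $j\ge j_0$, the set $\Lambda_n$ contains $k_j$ whenever it meets $Y_j$. It follows that
$$N:=|\Lambda_n\cap\operatorname{supp}u|\le\tfrac23|\Lambda_n|+2j_0 .$$
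The assertion now follows from $e_n\ge E_N(u)$. ∎

## 8. Finite elements

We use the setting of [DS, §3.1]. The problem is $-\Delta u=f\in L^2(\Omega)$, $u\in H_0^1(\Omega)$, on a bounded polyhedral Lipschitz domain in $\mathbb R^d$, $d\ge2$. We use Lagrange elements of fixed degree $p$ on the family $\mathbb T$ of conforming newest-vertex bisection refinements of a suitably initialized mesh $\mathcal T_0$.

The standard adaptive method generates meshes $\mathcal T_j$ from almost minimal Dörfler sets $\mathcal M_j$ for the residual estimator. With $h_T=|T|^{1/d}$ and $\Pi_T$ the $L^2(T)$-projection onto $\mathbb P_{p-1}$, the total error is
$$\operatorname{err}(\mathcal T)^2=\|\nabla(u-u_{\mathcal T})\|_{L^2}^2+\sum_{T\in\mathcal T}h_T^2\|f-\Pi_Tf\|_{L^2(T)}^2 .$$
It does not increase under refinement.

**Theorem 4.** *For every $\theta\in(0,1)$ there are $C,c>0$, independent of $f$ and $n$, such that every $\mathcal T\in\mathbb T$ with $\operatorname{err}(\mathcal T)\le c\operatorname{err}(\mathcal T_n)$ satisfies*
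$$\#\mathcal T_{n+1}-\#\mathcal T_0\le C(\#\mathcal T-\#\mathcal T_0).$$

We use four known facts.

1. *Linear convergence* [CKNS]: $\operatorname{err}(\mathcal T_{j+L})\lesssim\rho^L\operatorname{err}(\mathcal T_j)$ for some $\rho<1$.
2. *Closure* ([BDD]; see [DS, §2.1] for general $d$): $\#\mathcal T_{n+1}-\#\mathcal T_0\lesssim\sum_{j\le n}\#\mathcal M_j$.
3. *Comparison:* there are $K,\delta>0$ such that $\#\mathcal M_j\le K(\#\mathcal T_\star-\#\mathcal T_j)$ whenever $\mathcal T_\star\in\mathbb T$ refines $\mathcal T_j$ and $\operatorname{err}(\mathcal T_\star)\le\delta\operatorname{err}(\mathcal T_j)$. For small θ this is in [S, CKNS]. For all θ it is the extended comparison lemma of the preprint [DS], combined with the equivalence of estimator and total error.
4. *Localization* [V]: $\|\nabla(u-u_{\mathcal T})\|_{L^2}^2\simeq\sum_{T\in\mathcal T}\min_{v\in\mathbb P_p}\|\nabla(u-v)\|_{L^2(T)}^2$, uniformly in $\mathcal T\in\mathbb T$.

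*Proof.* Let $\Lambda(\mathcal T)$ be the set of simplices bisected in producing $\mathcal T$, so that $|\Lambda(\mathcal T)|=\#\mathcal T-\#\mathcal T_0$. The usual conforming overlay $\mathcal T\vee\mathcal T'$ corresponds to the union of these sets. Let $\mathcal T\wedge\mathcal T'$ be the mesh corresponding to their intersection. Each of its elements belongs to $\mathcal T$ or to $\mathcal T'$.

The mesh $\mathcal T\wedge\mathcal T'$ is conforming. Indeed, let $T_1,T_2$ be two of its elements. Then $T_1$ belongs to a conforming mesh in which $T_2$ is a union of elements. So $T_1\cap T_2$ is a convex union of faces of $T_1$, and hence is empty or a face of $T_1$. The same holds with the roles exchanged.

By fact 4, $\operatorname{err}^2$ is equivalent to a sum of nonnegative element contributions that do not depend on the mesh. Therefore
$$\operatorname{err}(\mathcal T\wedge\mathcal T')\le C_0\big(\operatorname{err}(\mathcal T)+\operatorname{err}(\mathcal T')\big).$$
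This is a weak relative of the lower diamond estimate of [DKS].

Put $c=\delta/(2C_0)$. By fact 1, choose $L$ with $\operatorname{err}(\mathcal T_{j+L})\le c\operatorname{err}(\mathcal T_j)$ for all $j$. For $j\le n$, fact 3 then applies to $\mathcal T_\star=(\mathcal T_j\vee\mathcal T)\wedge\mathcal T_{j+L}$ and gives
$$\#\mathcal M_j\le K\,\big|\Lambda(\mathcal T)\cap\big(\Lambda(\mathcal T_{j+L})\setminus\Lambda(\mathcal T_j)\big)\big| .$$
As in Lemma 1, the sum over $j\le n$ is at most $KL|\Lambda(\mathcal T)|$. Fact 2 completes the proof. ∎
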